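# ARBITRARY SELF-SIMILAR LIMITS FOR FINITE VARIANCE FUNCTIONALS OF GAUSSIAN SEQUENCES

Claude

*Autonomous unpublished manuscript*

We determine which processes are limits of $n^{-H}\sum_{i\le nt}f(X_i)$ when $X$ is a vector-valued stationary Gaussian sequence and $\frac12<H<1$. Every $H$-self-similar process with stationary increments occurs, and a single entire function $f$ of six variables suffices for all of them. For real Gaussian sequences, a centered square-integrable $f$ can produce an $\alpha$-stable Lévy motion, $1<\alpha<2$, if and only if it is odd and not a polynomial. In particular, the signs of a Gaussian sequence can be attracted to a limit with infinite variance.

**1. Introduction.** By a *Gaussian moving average* in $\mathbb R^d$ we mean a sequence

$$X_i=\sum_{j=0}^\infty b_j\xi_{i-j},\tag{1.1}$$

where the $\xi_i$ are independent $N(0,I_d)$ vectors and the real $d\times d$ matrices $b_j$ satisfy $\sum b_jb_j^T=I_d$. Such a sequence is stationary and mixing. For a function $f$ with $Ef(X_0)=0$ and $Ef(X_0)^2<\infty$, put

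$$S(t)=\sum_{i=1}^{\lfloor t\rfloor}f(X_i).$$

When $d=1$, we write $f=\sum f_kh_k$ for the expansion in monic Hermite polynomials and $r(n)=EX_0X_n$. Convergence of processes means convergence of finite-dimensional distributions, along the full sequence of integers.

This paper asks which processes $Z$ can be the limit of $n^{-H}S(nt)$ in the long-range dependent regime $\frac12<H<1$. A necessary condition goes back to Lamperti [14]. The process must have stationary increments and satisfy $Z(c\,\cdot)\stackrel d=c^HZ(\cdot)$ for $c>0$. We call such a process *$H$-sssi*.

For regularly varying covariances, the limit is a Hermite process or Brownian motion, according to the first nonzero $f_k$ [4, 6, 20]. Other limits appear when the covariance oscillates at finitely many frequencies [9, 16] or when $X$ is vector-valued [2, 7], but they are again built from multiple Wiener–Itô integrals. Sly and Heyde [18] obtained stable Lévy motion, alone or added to a Hermite process, by letting $f(X_0)$ have infinite variance. They also observed that fractional stable motions do not arise in their model.

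We show that Lamperti's condition is the only restriction, even when $f(X_0)$ has moments of all orders.

THEOREM 1.1. *There is a function $f:\mathbb R^6\to\mathbb R$, which extends to an entire function and satisfies $|f(x)|\le e^{|x|}$, with the following property. For every $H\in(\frac12,1)$ and every $H$-sssi process $Z$, there is a Gaussian moving average in $\mathbb R^6$ such that $Ef(X_0)=0$ and*

$$n^{-H}\sum_{i=1}^{\lfloor nt\rfloor}f(X_i)\to Z(t).$$

Nothing is assumed about the moments, symmetry or paths of $Z$. The limits therefore include skewed stable Lévy motions, linear fractional stable motions and the composite processes of [18]. The law of $f(X_0)$ is the same in every case.

In dimension one there is a dichotomy. To state it, write $e(x)=\exp(2\pi\sqrt{-1}\,x)$. For a step function $\varphi=\sum\beta_k1_{(0,t_k]}$, put $Z(\varphi)=\sum\beta_kZ(t_k)$. Suppose that $E\exp(\sqrt{-1}\,Z(\varphi))=\exp(-\Theta(\varphi))$. Then $Z$ is *symmetric $\alpha$-stable Lévy motion* if $\Theta(\varphi)=\int|\varphi|^\alpha$, and *harmonizable fractional stable motion* if

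$$\Theta(\varphi)=\int_0^\infty\Big|\int\varphi(t)e(\lambda t)\,dt\Big|^\alpha\lambda^{\alpha(1-H)-1}\,d\lambda .$$

Both have infinite variance when $\alpha<2$; see [17]. Properties of $f$ are understood up to null sets.

THEOREM 1.2. *Let $d=1$, and let $f$ be odd and not a polynomial. Let $1<\alpha<2$ and let $\epsilon(n)\to0$. There is a Gaussian moving average, with $|r(n)|\le n^{-\epsilon(n)}$ for all large $n$, such that $n^{-1/\alpha}S(nt)$ converges to symmetric $\alpha$-stable Lévy motion.*

*For all $0<\alpha<2$ and $\frac12<H<1$, the same holds with $n^{-H}S(nt)$ converging to harmonizable fractional stable motion.*

The conditions on $f$ and the rate of decay are sharp.

THEOREM 1.3. *Let $X$ be a real stationary Gaussian sequence with standard marginals and $r(n)\to0$. Suppose that $f$ is a polynomial, or that $f$ is not odd, or that $r(n)=O(n^{-\epsilon})$ for some $\epsilon>0$. If $a_n/\sqrt n\to\infty$ and $(S(n)-a_n')/a_n$ converges in law for some constants $a_n'$, then the limit has finite moments of all orders.*

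Sly and Heyde found summands of infinite variance whose limit has all moments. Theorem 1.2 shows that the reverse also happens. Surgailis [19] obtained stable limits for bounded functions of moving averages, but there the heavy tails come from the innovations. Odd functions also need separate treatment in the spectral central limit theorem of [15].

There are related existence theorems in ergodic theory, where Gaussian, stable and other limits are realized on a given dynamical system [1, 5, 11, 13]. We borrow from them the idea of making separate blocks responsible for separate time scales. Their observables are measurable functions built for the desired limit, and on a Gaussian shift they may depend on the whole trajectory. Here $f$ is fixed and sees only $X_i$.

The mechanism is resonance, which for finitely many frequencies appears in [9, 16]. A product of oscillating Gaussian variables contributes to long sums only if its frequencies cancel. We use resonances whose order grows slowly with the time scale, so that every fixed chaos is eventually negligible. The stable laws in Theorem 1.2 then arise from high powers of Gaussian variables, as for the sums of random exponentials in [3].

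As an example, let $d=1$ and $f(x)=\operatorname{sign}(x-c)-E\operatorname{sign}(X_0-c)$. If $c\neq0$, every limit of $n^{-H}S(nt)$ for a sequence (1.1) has all moments. If $c=0$, then $S$ has steps $\pm1$, yet it can converge to symmetric $\alpha$-stable Lévy motion for any $\alpha\in(1,2)$. Since the steps are bounded, this convergence cannot hold in the Skorohod $J_1$-topology.

By Theorem 1.3, a limit in dimension one is symmetric or has all moments. So Theorem 1.1 fails for $d=1$. We do not determine the least possible dimension, nor the full list of limits when $d=1$.

**2. Proof.** We write $\|\cdot\|$ for the $L^2$ norm. The facts we use about Wick products, denoted by colons, can be found in [10].

*Oscillators.* An *oscillator* with frequency $\lambda$ and lifetime $\tau\ge1$ is a centered stationary complex Gaussian sequence with

$$EY(i)\overline{Y(0)}=e(\lambda i)\exp(-|i|/\tau),\qquad EY(i)Y(0)=0.$$

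Thus $Y(0)$ is a standard complex Gaussian variable.

Let $Y=(Y_a)$ be a countable family of independent oscillators. A *monomial* is a finite product $\mu=\prod_a:\!Y_a^{p_a}\overline Y_a^{\,p_a'}\!:$, evaluated at time $0$. Its *net exponent* in $Y_a$ is $p_a-p_a'$. The monomials are an orthogonal basis for the square-integrable functions of $Y(0)$, and $\|\mu\|^2=\prod p_a!\,p_a'!$.

For such a function $G$, let $G(i)$ be its value at $Y(i)$, and let $\Sigma_nG=\sum_{i=1}^nG(i)$. Distinct monomials are orthogonal at all pairs of times, and

$$E\mu(i)\overline{\mu(0)}=\|\mu\|^2e(\lambda i)\exp(-|i|/\tau),\quad \lambda=\sum(p_a-p_a')\lambda_a,\quad \frac1\tau=\sum\frac{p_a+p_a'}{\tau_a}.\tag{2.1}$$

We call $\lambda$ and $\tau$ the frequency and lifetime of $\mu$.

LEMMA 2.1. (i) *If every monomial of $G$ has lifetime at most $\tau$, where $\tau\ge1$, then*

$$\|\Sigma_nG\|^2\le3\|G\|^2n\min(n,\tau)\le 3\|G\|^2n^{2H}\tau^{2-2H}.$$

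(ii) *If every monomial of $G$ has lifetime at least $\tau$ and the same frequency $\lambda$, with $0<|\lambda|\le\frac12$, then*

$$\Big\|\Sigma_nG-G\int_0^ne(\lambda s)\,ds\Big\|\le C\|G\|\Big(1+\sqrt{n/\tau}\,\min(n,|\lambda|^{-1})\Big).$$

PROOF. By orthogonality, we may assume that $G$ is a multiple of one monomial and has norm one. Part (i) follows by summing (2.1).

For (ii), we may take $\tau$ to be the lifetime of $G$. Put $\rho=\exp(-1/\tau)$ and $z=\rho e(\lambda)$. By (2.1), the variables $\zeta_i=G(i)-zG(i-1)$ are orthogonal and have variance $1-\rho^2\le2/\tau$. Also,

$$\Sigma_nG=G\sum_{i=1}^nz^i+\sum_{i=1}^n\zeta_i\sum_{l=0}^{n-i}z^l.$$

Let $L=\min(n,|\lambda|^{-1})$. Summation by parts bounds each inner sum by $CL$, so the second term has norm at most $CL\sqrt{n/\tau}$. It also gives

$$\Big|\sum_{i\le n}(z^i-e(\lambda i))\Big|\le CL(1-\rho^n)\le CL\sqrt{n/\tau}.$$

Finally, $\sum_{i\le n}e(\lambda i)-\int_0^ne(\lambda s)\,ds$ is bounded uniformly in $n$ and $|\lambda|\le\frac12$. □

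Call an error *negligible* if its norm is $o(n^H)$. With $\gamma=\min(H-\frac12,1-H)$, put

$$B_m(n)=2^{m(H-1)}\sqrt{n\min(n,2^m)}\le n^H2^{-\gamma|m-\log_2n|}.$$

Then

$$\sum_{m\ge1}\delta_mB_m(n)=o(n^H)\qquad\text{whenever }\delta_m\to0.\tag{2.2}$$

Suppose that $\|G\|\le2^{m(H-1)}$ and $\tau=T2^m$. The norm in Lemma 2.1(i) is then at most $\sqrt{3T}B_m(n)$, for $T\ge1$. If $|\lambda|\ge2^{-m-2}$, the norm in (ii) is at most $C(2^{m(H-1)}+T^{-1/2}B_m(n))$.

We now build Gaussian sequences from oscillators. Divide the oscillators into *groups*. Give each $Y_a$ an integer *charge* $q_a$ and a *weight* $u_a\in\mathbb C^d$, where $\sum|u_a|^2\le\frac14$. Give each group $g$ a number $\theta_g\in\mathbb R/\mathbb Z$. Writing $g(a)$ for the group of $Y_a$, define

$$X_i=\xi_i'+\sum_a2\operatorname{Re}\big(u_a\,e(iq_a\theta_{g(a)})Y_a(i)\big).\tag{2.3}$$

Here $\xi'$ is an independent Gaussian white noise, with covariance chosen so that $X_i$ is $N(0,I_d)$. This covariance is at least $I_d/2$. Hence $X$ has an absolutely continuous spectral measure, with density bounded below by a positive multiple of $I_d$. Every stationary Gaussian sequence with these properties has a representation (1.1), by [21].

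A monomial is *neutral* if $\sum_{a\in g}(p_a-p_a')q_a=0$ for every group $g$. Let $F$ be the sum of the neutral terms in the expansion of $E[f(X_0)\mid Y(0)]$. It does not depend on $\theta$. When $f(X_0)$ is a Wick product of coordinates, this conditional expectation is found by deleting $\xi_0'$ and expanding multilinearly.

LEMMA 2.2. *For square-integrable $f$, possibly complex-valued, and almost every $\theta$,*

$$\|S(n)-\Sigma_nF\|^2=O(n\log^4n).$$

PROOF. Let $R_\omega$ multiply each $Y_a$ by $e(q_a\omega_{g(a)})$. Then $f(X_i)=\Phi(\xi_i',R_{i\theta}Y(i))$ for a fixed function $\Phi$, and $F$ is the average of $\Phi(\xi_0',R_\omega Y(0))$ over $\xi_0'$ and uniform $\omega$.

Take $\theta$ and $\omega$ independent and uniform. Replacing $Y$ by $R_\omega Y$ changes neither its law nor $F(i)$. So we may replace the differences $f(X_i)-F(i)$, jointly with $\theta$, by

$$D_i=\Phi(\xi_i',R_{\omega+i\theta}Y(i))-F(i).$$

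The points $\omega+i\theta$ are uniform and pairwise independent. Given $Y$, the $D_i$ are therefore centered and pairwise independent. In particular, they are orthogonal. The Rademacher–Menshov inequality gives

$$E\max_{n\le2^s}\Big|\sum_{i\le n}D_i\Big|^2\le Cs^22^s.$$

Multiply by $s^{-4}2^{-s}$ and sum over $s\ge1$. The sum is finite, so the corresponding sum of conditional expectations given $\theta$ is finite almost surely. □

We always fix such a $\theta$. Since $H>\frac12$, it then suffices to study $\Sigma_nF$.

*Proof of Theorem 1.1.* We first write $Z$ as a limit of sums of random periodic functions. We then replace these functions by polynomials in Gaussian variables. Finally, we construct $f$ so that these polynomials appear in $F$.

Let $M_1<M_2<\cdots$ be integers with

$$j!\mid M_j,\qquad M_j\ge j^2,\qquad M_{j+1}\ge2M_j.\tag{2.4}$$

The integers $m\in[M_j,M_{j+1})$ are the *levels* of *stage* $j$. The first $j$ of them are *initial*.

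Let $W_1,W_2,\dots$ be independent standard complex Gaussian variables. As fixed functions of $|W_j|$, define an offset $o_j$, uniform on $\{0,\dots,j-1\}$, and a variable $\upsilon_j$, uniform on $[0,1]$ and independent of $o_j$. A level $m$ of stage $j$ is *active* if $m\equiv o_j\pmod j$. Its *depth* $r$ is the distance to the preceding active level, with $r=1$ for $m=M_1$. Thus $r=j$ at noninitial levels, while $r=o_j+j-1-o_{j-1}$ at initial levels when $j\ge2$. In all cases, $1\le r\le2j$.

Consider the finite set of maps from $4^{-j}\mathbb Z\cap[0,1)$ to $8^{-j}\mathbb Z\cap[-j,j]$. Fix a finite family $\mathcal Z_j$ of random maps, each a function of $\upsilon_j$, whose laws are $1/j$-dense in total variation among all laws on this set. Given $Z$, restrict it to the grid, truncate it at $\pm j$ and round it to $8^{-j}\mathbb Z$. Choose $Z_j\in\mathcal Z_j$ whose law is within $1/j$ of the result.

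For an inactive level, put $z_m=0$. For an active level of stage $j$ and depth $r$, put

$$z_m(x)=8^j\int_x^{x+8^{-j}}Z_j\big(2^{-r}\lfloor2^r\{y\}\rfloor\big)\,dy,$$

where $\{y\}$ is the fractional part. This function has period one, with $|z_m|\le j$ and $|z_m'|\le16^j$. It agrees with the step function in the integrand outside *transition intervals*, whose total length in a period is at most $2^r8^{-j}\le2^{-j}$.

With independent uniform phases $U_m\in[0,1)$, define

$$S^*(t)=\sum_{m\ge M_1}2^{mH}\big(z_m(U_m+t2^{-m})-z_m(U_m)\big).$$

The bound on $z_m'$ shows that the series converges.

PROPOSITION 2.1. *For any sequence satisfying* (2.4), $n^{-H}S^*(\lfloor nt\rfloor)\to Z(t)$.

PROOF. Fix times $0=t_0<t_1<\dots<t_p=t$. Let $x=\log_2n\in[M_j,M_{j+1})$, and let $m_-\le x<m_+$ be consecutive active levels. The probability that an active level lies within $\sqrt j$ of $x$ is $O(j^{-1/2})$. We discard this event and split the normalized sum into four parts.

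The levels $m\le m_-$ contribute at most $Cj2^{-H\sqrt j}$, which tends to zero.

A level $m>x+j^2$ has stage at most $j+1+(m-x)/j^2$. These levels contribute at most

$$t\sum_{m>x+j^2}16^{\,j+1+(m-x)/j^2}\,2^{-(1-H)(m-x)}\to0.$$

An active level with $m_+<m\le x+j^2$ contributes zero throughout $[0,nt]$, except with conditional probability at most $2^{-j}+nt2^{-(m-r)}$ given the offsets. The integers $m-r$ are distinct and at least $m_+$. So these probabilities sum to at most $j^22^{-j}+2t2^{-\sqrt j}\to0$.

There remains the level $m=m_+$, whose stage $j'$ is $j$ or $j+1$. With probability tending to one, all the points $U_m+\lfloor nt_k\rfloor2^{-m}$ lie in $[0,1)$ and outside the transition intervals. Round them down to multiples $s_k$ of $2^{-r}$. The contribution at time $t_k$ is then

$$(2^m/n)^H\big(Z_{j'}(s_k)-Z_{j'}(s_0)\big).$$

Condition on the offsets and on $U_m$, which are independent of $Z_{j'}$. We have $P(|Z(s)|>j')\le P(|Z(1)|>j')$ for $s\le1$. Hence $Z_{j'}$ can be coupled with $Z$ so that they differ by at most $8^{-j'}$ at all the $s_k$, with probability tending to one uniformly in the conditioning. Since $2^m/n\le2^r\le4^{j'}$, we may replace $Z_{j'}$ by $Z$.

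The resulting vector has the law of $\big(Z(2^m(s_k-s_0)/n)\big)_k$, and $2^m(s_k-s_0)/n=t_k+O(2^{-\sqrt j})$. Finally, $Z$ is continuous in probability, because $Z(t+h)-Z(t)\stackrel d=h^HZ(1)$. □

We next pass to polynomials. Let $Y=|Y|e(U)$ be a standard complex Gaussian variable, independent of the $W_j$. Since $z_m'$ is bounded and has mean zero over a period,

$$z_m'(U+s)=\sum_{p\ne p'}c_{m,p,p'}\,e((p-p')s):\!Y^p\overline Y^{\,p'}\!:\tag{2.5}$$

in $L^2$, for every $s$. In stage $j$, the coefficients are functions of $|W_j|$ and $|W_{j-1}|$. At noninitial levels they involve only $|W_j|$, and they depend on $m$ only through $m\bmod j$. As $m$ and $Z_j\in\mathcal Z_j$ vary, only finitely many families of coefficients occur, and these families do not depend on the choice of $M_1,M_2,\dots$. We can therefore choose $K=K_j$ so that truncating (2.5) to $p+p'\le K$ always causes an error of norm at most $1/j$.

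Take independent standard complex Gaussian variables $Y_{m,s,l}$, for $s\le N$ and $l\le K$. Let $A=(A_+,A_-)$ range over pairs of disjoint subsets of $\{1,\dots,N\}$ with

$$b=|A_+|+|A_-|\le K,\qquad \nu_A=|A_+|-|A_-|\ne0.$$

Put

$$\mu_{m,A}=\prod_{s\in A_+}\prod_{l=1}^KY_{m,s,l}\ \prod_{s\in A_-}\prod_{l=1}^K\overline Y_{m,s,l}.$$

The products $V_s=\prod_lY_{m,s,l}$ are i.i.d., with $EV_s=EV_s^2=0$ and $E|V_s|^2=1$. For such variables, the limit theorem for degenerate $U$-statistics [8] states that

$$p!\,p'!\,N^{-(p+p')/2}\sum_{|A_+|=p,\ |A_-|=p'}\mu_{m,A}\ \xrightarrow{d}\ :\!Y^p\overline Y^{\,p'}\!:\tag{2.6}$$

as $N\to\infty$, jointly in $(p,p')$. The second absolute moments converge to $p!\,p'!$, which are those of the limit. So the two vectors can be coupled arbitrarily closely in $L^2$. Choose $N=N_j$ so that substituting the left side of (2.6) in the truncated series causes a further error of at most $1/j$, uniformly in $s$ and over the finitely many families. Use independent couplings at different levels, independent also of the $W_j$.

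Put $c_{m,A}=|A_+|!\,|A_-|!\,N^{-b/2}c_{m,|A_+|,|A_-|}$ and

$$S^{**}(n)=\sum_m2^{m(H-1)}\sum_Ac_{m,A}\,\mu_{m,A}\int_0^ne(\nu_As2^{-m})\,ds.\tag{2.7}$$

At level $m$, the difference between $S^*(n)$ and $S^{**}(n)$ is the integral of a function with period $2^m$ and mean zero over a period. Its norm is thus at most $(2/j)2^{m(H-1)}\min(n,2^m)\le(2/j)B_m(n)$. By (2.2) and Proposition 2.1,

$$n^{-H}S^{**}(\lfloor nt\rfloor)\to Z(t).\tag{2.8}$$

Let $C_j\ge1$ bound $\sum_A(\|c_{m,A}\|+1)$ for all levels of stage $j$ and all choices of $Z_j$.

We now construct $f$. Write points of $\mathbb R^6$ as $(x,y,w_0,w_1)\in\mathbb R^2\times\mathbb C^2$, and read the index of $w$ modulo $2$. Put $\eta_1=\frac14$ and $D_0=M_0=0$. For $j=1,2,\dots$, make the following choices in order, ignoring $W_{j-1}$ when $j=1$. None of the choices depends on $H$ or $Z$.

(a) Put $T_j=(jKC_j)^2$ and $\delta_j=(jC_j\sqrt{T_j})^{-1}$. Choose a multiple $\Delta_j$ of $j$ so large that $\rho_j=2^{-\Delta_j/(jK^2)}$ satisfies $(1-\rho_j)^{-K^2}\le1+\delta_j$.

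(b) A *class* $\chi$ consists of an element of $\mathcal Z_j$, together with either the position of an initial level or a residue modulo $\Delta_j$ for noninitial levels. Once $Z_j$ is chosen, each level has a class, and $c_{m,A}=c_{\chi,A}$ depends only on that class. Number the triples $(\chi,s,l)$, and give the $v$th triple the integer

$$q(\chi,s,l)=(D_{j-1}+1)(2K^2+1)^v.$$

A signed sum of at most $K^2$ of these integers determines the net multiplicity of each one. Let $q(\chi,A)$ be the sum of $\pm q(\chi,s,l)$ over $s\in A_\pm$ and $l\le K$.

(c) Expand $c_{\chi,A}\,(W_j/|W_j|)^{-q(\chi,A)}$ in Wick monomials. Each has net exponent $-q(\chi,A)$ in $W_j$ and $0$ in $W_{j-1}$. Let $\Psi_{\chi,A}(W_j,W_{j-1})$ be a finite partial sum with error at most $\delta_j$ in $L^2$. Choose an integer $D_j>D_{j-1}$ that bounds the degrees of these polynomials. We write $\Psi[\cdot,\cdot]$ for the result of substituting other Gaussian variables inside the Wick products.

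(d) Choose $0<\eta_{j+1}\le\eta_j/4$ so small that, for all later choices with $\eta_{k+1}\le\eta_k/4$,

$$\Big\|\Psi_{\chi,A}\Big[\sum_{k\ge0}\frac{\eta_{j+2k}}{\eta_j}W_{j+2k},\ \sum_{k\ge0}\frac{\eta_{j-1+2k}}{\eta_{j-1}}W_{j-1+2k}\Big]-\Psi_{\chi,A}(W_j,W_{j-1})\Big\|\le\delta_j .$$

This is possible because Wick products are continuous in $L^2$.

(e) With Wick products taken under $N(0,I_6)$, define the polynomial

$$P_j=\sum_{\chi,A}\frac{h_{bK-K+b}(x)\,h_{K-b}(y)}{(bK)!}\ \Psi_{\chi,A}\Big[\frac{w_j}{\eta_j},\frac{w_{j-1}}{\eta_{j-1}}\Big].$$

Choose $\kappa_j\in(0,1]$ so that $\kappa_j\|P_j\|2^{M_{j-1}}\le2^{-j}$, and so that the real polynomial $\kappa_j\operatorname{Re}P_j$, extended to $z\in\mathbb C^6$, is bounded by $2^{-j}e^{|z|}$.

(f) Choose $M_j$, subject to (2.4), so large that

$$2^{M_j}\ge2^jT_jD_j,\qquad (C_j+2NK)\sum_{m\ge M_j}(2^{-m/j}/\kappa_j)^{1/K^2}\le2^{-j-3}.$$

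Set $f=\operatorname{Re}\sum_j\kappa_jP_j$. This function is centered, entire and bounded by $e^{|x|}$. Since $Z$ is real, it suffices to prove the limit theorem for the complex function $\sum\kappa_jP_j$.

Now fix $H$ and $Z$, and hence the $Z_j$ and the class of each level. Group $j$ consists of the following oscillators.

- An oscillator $W_j$ with charge $1$, frequency $0$ and lifetime $4^{M_{j+1}}$. Its weight is $\frac12\eta_j(1,-\sqrt{-1})$ in the two real coordinates of $w_j$, so it adds $\eta_jW_j$ to $w_j$.
- If $j\ge1/(1-H)$, oscillators $Y_{m,s,l}$ for all levels $m$ of stage $j$. The charge is $q(\chi,s,l)$, where $\chi$ is the class of $m$. The lifetime is $T_j2^m$. The frequency is $2^{-m}$ if $l=1$ and $0$ otherwise. The weight is $(\varepsilon_m,\varepsilon_m^{K+1})$ in the coordinates $(x,y)$, where $\varepsilon_m>0$ is given by
$$\kappa_j\varepsilon_m^{K^2}=2^{m(H-1)}.$$

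By (f), $\sum|u_a|^2\le\frac14$, so (2.3) defines a Gaussian moving average. Also by (f), the sum of $C_j2^{m(H-1)}$ over all levels is finite.

We compute the neutral part of $\kappa_jP_j$. Monomials containing an oscillator from a group $j'\le j-2$ have lifetime at most $4^{M_{j-1}}$. By (e) and Lemma 2.1(i), their contribution has norm at most $2^{-j}\sqrt{3n}$. This is negligible after summing over $j$.

Consider any other neutral monomial arising from the term $(\chi,A)$ of $P_j$. For $j'>j$, the net exponent of $W_{j'}$ is at most $D_j$ in modulus, while the other charges in group $j'$ are multiples of $D_{j'-1}+1>D_j$. So this net exponent is zero. It follows from (c) that $W_j$ has net exponent $-q(\chi,A)$. The $Y$-factors from group $j$ must therefore have total charge $q(\chi,A)$.

There are exactly $bK\le K^2$ $Y$-factors in all. By (b), they must consist of one factor $Y_{m,s,l}$ for each $s\in A_+$ and $l\le K$, and one factor $\overline Y_{m,s,l}$ for each $s\in A_-$ and $l\le K$. The levels of these factors may differ, but all have class $\chi$. In particular, a class with no oscillators contributes nothing.

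These neutral terms thus factor as a sum of such $Y$-products, multiplied by a function $\widetilde\Psi_{\chi,A}$ of the $W$'s. This function is an orthogonal projection of the first term in (d), and the projection fixes the second term. Hence $\|\widetilde\Psi_{\chi,A}-\Psi_{\chi,A}\|\le\delta_j$.

Sort the $Y$-products by their lowest level $m$. If all levels equal $m$, the product is $\mu_{m,A}$, and its coefficient is

$$\kappa_j\,\varepsilon_m^{\,bK-K+b}\,\varepsilon_m^{(K+1)(K-b)}=\kappa_j\varepsilon_m^{K^2}=2^{m(H-1)}.$$

This does not depend on $b$, which is the purpose of the coordinate $y$. If the levels are $m+n_k\Delta_j$, the coefficient is at most $2^{m(H-1)}\prod_k\rho_j^{n_k}$. By (a), the coefficients with $(n_k)\ne0$ sum to at most $\delta_j2^{m(H-1)}$.

Discard the products with unequal levels, and replace $\widetilde\Psi$ by $\Psi$. At level $m$, the error has norm at most $2C_j\delta_j2^{m(H-1)}$, and its monomials have lifetime at most $T_j2^m$. By Lemma 2.1(i), its partial sum has norm $O(1/j)B_m(n)$. The total is negligible by (2.2). We are left with

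$$\Sigma_n\Big(\sum_m2^{m(H-1)}\sum_A\mu_{m,A}\Psi_{\chi,A}\Big).$$

Every monomial of $\mu_{m,A}\Psi_{\chi,A}$ has frequency $\nu_A2^{-m}$, of modulus between $2^{-m}$ and $\frac12$. Recall that $W_{j-1}$ occurs only when $m<M_j+j$. By (f), each $W$ that occurs therefore has lifetime at least $D_jT_j2^m$. So each monomial has lifetime at least $T_j2^m/(K^2+1)$.

By Lemma 2.1(ii), we may replace the partial sum of each term by its value at time $0$ multiplied by $\int_0^ne(\nu_As2^{-m})\,ds$. The error at level $m$ is $O(C_j2^{m(H-1)})+O(1/j)B_m(n)$. By (c), we may then replace $\Psi_{\chi,A}$ by $c_{\chi,A}(W_j/|W_j|)^{-q(\chi,A)}$, with a further error $O(1/j)B_m(n)$. These errors are negligible in total.

Finally, the variables $Y_{m,s,l}(W_j/|W_j|)^{-q(\chi,s,l)}$ at time $0$ are independent standard complex Gaussians, and are independent of all the $W$'s at time $0$. Written in these variables, what remains is exactly (2.7), apart from the finitely many levels with $j<1/(1-H)$. Those levels contribute a bounded amount in $L^2$. Theorem 1.1 now follows from (2.8) and Lemma 2.2. □

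*Proof of Theorem 1.2.* Put $H=1/\alpha$ in the Lévy case. Let $Y,Y_1,Y_2$ be independent standard complex Gaussian variables. We use random functions $V(t)=(\sum_lY_le(\lambda_lt))^p$, with one or two terms in the sum, and put

$$\Theta_V(\varphi)=\int_0^\infty E\Big|\ell^{H-1}\int\varphi(t)V(t/\ell)\,dt\Big|^\alpha\frac{d\ell}\ell.$$

In the harmonizable case, take $p=1$ and $V(t)=Y_1e(t)$. Then $\Theta_V$ is a constant multiple of $\Theta$. In the Lévy case, take $p\ge2$ a power of two and

$$V(t)=e(t/2)\big(Y_1e(-t/2)+Y_2e(t/2)\big)^p.\tag{2.9}$$

In both cases, all frequencies of $V$ have modulus at least $\frac12$. Hence

$$\Big\|\ell^{H-1}\int\varphi(t)V(t/\ell)\,dt\Big\|\le C_\varphi C_V\min(\ell^H,\ell^{H-1}).\tag{2.10}$$

LEMMA 2.3. *Let $1<\alpha<2$ and $H=1/\alpha$, and let $V$ be given by* (2.9). *There are constants $A_p>0$ such that $\Theta_V(\varphi)/A_p\to\int|\varphi|^\alpha$ as $p\to\infty$, for every step function $\varphi$.*

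PROOF. Put $R=|Y_1|+|Y_2|$ and $\rho=|Y_2|/R$. Up to a factor of modulus one that does not depend on $t$, we have $V(t)=R^p\Lambda(t-s)$. Here $s$ is uniform on $[0,1]$ and independent of $(R,\rho)$, and

$$\Lambda(t)=e((1-p)t/2)\,(1-\rho+\rho e(t))^p.$$

Let $\|\cdot\|_\alpha$ denote the $L^\alpha$ norm under the probability measure with density proportional to $R^{\alpha p}$. Under this measure, $s$ is still uniform and independent of $\rho$, while $\rho$ has density proportional to

$$\rho(1-\rho)\big(1+(2\rho-1)^2\big)^{-\alpha p/2-2}.$$

Let $\varphi_\ell(s)=\sum_{v\in\mathbb Z}(-1)^v\varphi(\ell(s+v))$. Since $\Lambda(t+1)=-\Lambda(t)$,

$$\frac{\Theta_V(\varphi)}{ER^{\alpha p}}=\int_0^\infty J(\ell)^\alpha\frac{d\ell}\ell,\qquad J(\ell)=\ell^{1/\alpha}\Big\|\int_{-1/2}^{1/2}\varphi_\ell(s+t)\Lambda(t)\,dt\Big\|_\alpha.$$

For $|t|\le\frac12$, we have $|\Lambda(t)|\le\exp(-8p\rho(1-\rho)t^2)$. The event $|\rho-\frac12|>\frac14$ has exponentially small probability, so $\|\Lambda(t)\|_\alpha\le C\exp(-cpt^2)$.

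With probability bounded away from zero, $\rho=\frac12+x/\sqrt p$ with $|x|\le1$. Uniformly in such $x$, we have $\Lambda(t/\sqrt p)\to e(xt)\exp(-\pi^2t^2/2)$, and this limit has integral $\sqrt{2/\pi}\exp(-2x^2)$. By dominated convergence,

$$a_p:=\Big\|\int_{-1/2}^{1/2}\Lambda(t)\,dt\Big\|_\alpha\ge cp^{-1/2}$$

for large $p$.

Let $\varphi$ be supported in $[0,\ell_0]$, and put $I=(\int|\varphi|^\alpha)^{1/\alpha}$. The alternating sums $\varphi_\ell$ are uniformly bounded. For $\ell\ge\ell_0$, we also have

$$\ell^{1/\alpha}\|\varphi_\ell(s)\|_\alpha=I,\qquad\|\varphi_\ell(s+t)-\varphi_\ell(s)\|_\alpha\le C|t|^{1/\alpha},\qquad\int_0^1|\varphi_\ell|\le C/\ell.$$

Minkowski's inequality gives the first two of the following bounds, and Young's inequality gives the third:

$$\begin{aligned}J(\ell)&\le Cp^{-1/2}\ell^{1/\alpha},&&\ell\le\ell_0,\\ |J(\ell)-a_pI|&\le Cp^{-1/2}(\ell/\sqrt p)^{1/\alpha},&&\ell_0\le\ell\le\sqrt p,\\ J(\ell)&\le Cp^{-1/2}(\sqrt p/\ell)^{1-1/\alpha},&&\ell\ge\sqrt p.\end{aligned}$$

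Thus the norm of $J$ in $L^\alpha(d\ell/\ell)$ is $a_pI(\log(\sqrt p/\ell_0))^{1/\alpha}+O(p^{-1/2})$. Take $A_p=a_p^\alpha\,ER^{\alpha p}\log\sqrt p$. □

Fix one of these functions $V$. Since $f$ is odd and not a polynomial, there are arbitrarily large odd $k>p$ with $f_k\ne0$. For such $k$, put

$$v=k-p,\qquad g=\alpha v/2,\qquad N=\lceil \exp g\rceil,\qquad\zeta=g^{-v/2}Y^v.$$

The law of $\zeta$ is rotation invariant. For every $x>0$,

$$\exp(g)\,P(|\zeta|>x)=\exp\big(-g(x^{2/v}-1)\big)\le x^{-\alpha},$$

and the left side tends to $x^{-\alpha}$ as $k\to\infty$. Since $0<\alpha<2$, it follows that $NE(1-\cos\operatorname{Re}(z\zeta))$ is at most $C|z|^\alpha$. It also converges to $c_\alpha|z|^\alpha$, locally uniformly in $z\in\mathbb C$, for some $c_\alpha>0$.

For $a>0$ and independent copies $(\zeta_\ell,V_\ell)$ of $(\zeta,V)$, consider

$$\sum_{\ell\in2^{\mathbb Z/N}}\operatorname{Re}\Big(a\,\zeta_\ell\,(\ell/n)^{H-1}\int\varphi(t)V_\ell(nt/\ell)\,dt\Big).\tag{2.11}$$

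The characteristic function of each summand is $1-O(1/N)$. The sum of their logarithms is asymptotically a Riemann sum in $\log(\ell/n)$, with mesh $(\log2)/N$, and (2.10) controls its tails. So as $k\to\infty$, (2.11) converges to the symmetric stable law with exponent $c_\alpha a^\alpha\Theta_V(\varphi)/\log2$. The convergence is uniform in $n$, in the Lévy metric.

By Lemma 2.3 and a diagonal choice, we obtain a sequence of *types* $(V_j,a_j,k_j)$, $j\ge1$, with the following property. Let $Z_{j,n}(\varphi)$ denote (2.11) for type $j$. Then, for every $\varphi$ with rational times and coefficients,

$$Z_{j,n}(\varphi)\xrightarrow{d}Z(\varphi)\quad\text{as }j\to\infty,\text{ uniformly in }n.\tag{2.12}$$

We pass gradually from one type to the next. Choose new integers $M_j$, with $M_0\ge2$ and $M_j\ge2M_{j-1}$. Let $\omega_j$ be the piecewise linear tent function supported on $[M_{j-1},M_{j+1}]$, with peak $\omega_j(M_j)=1$. Then $\sum_j\omega_j=1$ on $[M_1,\infty)$.

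Give $\ell\in2^{\mathbb Z/N_j}$ the level $m=\lfloor\log_2\ell\rfloor$. Create one group for each pair $(j,\ell)$ with $\omega_j(m)>0$. It contains an oscillator $Y$ of charge $p$ and frequency $0$, and the one or two oscillators $Y_l$ of charge $-v$ and frequency $\lambda_l/\ell$. All have lifetime $m2^m$. They share the real weight $u$ determined by

$$2f_k\binom kpu^k=\omega_j(m)^{1/\alpha}a_j\,\ell^{H-1}g^{-v/2}.\tag{2.13}$$

From now on, $C_j$ denotes constants that depend on type $j$ but not on $M_0,M_1,\dots$. Only finitely many occur for each $j$. We take $M_{j-1}$ so large that all of them are at most $M_{j-1}^{1/4}$.

Let $s_m$ be the variance that level $m$ contributes to $X_0$. By (2.13), type $j$ contributes at most $C_j2^{-2m(1-H)/k_j}$ to it. Put $\psi(m)=\max_{n\le4^m}|\epsilon(n)|\log_2n$, which is $o(m)$. Increasing the $M_j$ if necessary, we have

$$s_m\le m^{-4}2^{-\psi(m)}.$$

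Then $\sum s_m\le\frac12$, so (2.3) defines a Gaussian moving average. For large $n$, splitting the sum at $m=\frac12\log_2n$ gives

$$|r(n)|\le\sum_ms_m\exp\big(-n/(m2^m)\big)\le\tfrac12\exp(-\sqrt n/\log_2n)+\tfrac12n^{-\epsilon(n)}\le n^{-\epsilon(n)}.$$

We now compute $F$. Since $k$ is odd and $p$ is a power of two, $v$ and $p$ are coprime. In a neutral monomial, the net exponent of $Y$ and the total net exponent of the $Y_l$ in any one group are therefore $bv$ and $bp$, for some integer $b$. The degree in that group is at least $|b|k$ and has the parity of $b$.

Because $f$ is odd, every monomial of $F$ has odd degree. So $b\ne0$ in some group, and the monomial has at least $k$ factors from that group. Call it *basic* if it has only $k$ factors altogether. The basic terms of a group add up to

$$2f_k\binom kpu^k\operatorname{Re}\Big(Y^v\Big(\sum_lY_l\Big)^p\Big).\tag{2.14}$$

Every other monomial of $F$ has $k$ factors from one group, at some level $m$, and a further factor from some level $m'$. Assign it to one such pair $(m,m')$, and let $G_{m,m'}$ be the sum of the terms assigned to that pair.

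In the expansion of $h_D(X_0)$, the squared norm of each term is $D!$ times a multinomial probability. The $D$ trials choose $Y_a$ and $\overline Y_a$ with probability $u_a^2$ each, and otherwise choose the white noise, which has probability at least $\frac12$. The terms of $F$ contain no white noise. A union bound over the positions of the $k+1$ specified factors shows that one group contributes at most

$$\sum_{D>k}f_D^2\,D!\;D^{k+1}(6u^2)^k\,s_{m'}\,2^{-(D-k-1)}$$

to $\|G_{m,m'}\|^2$. At most two types occur at level $m$, and type $j$ has $N_j$ groups there. By (2.13) and the choice of the $M_j$,

$$\|G_{m,m'}\|^2\le2m^{1/4}2^{2m(H-1)}s_{m'}.$$

The monomials of $G_{m,m'}$ have lifetime at most $m2^{\min(m,m')}$. Lemma 2.1(i) gives

$$n^{-2H}\|\Sigma_nG_{m,m'}\|^2\le6m^{5/4}s_{m'}\,2^{-(2-2H)(m-m')_+}.$$

The right side is summable over $(m,m')$: it decays exponentially in $m$ when $m'\le m/2$, and $\sum_{m'>m/2}s_{m'}=O(m^{-3})$. For each fixed pair, the left side is $O(n^{1-2H})$. By orthogonality and dominated convergence, the nonbasic terms are negligible.

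Apply Lemma 2.1(ii) to the monomials in (2.14). Their lifetime is $m2^m/k$, so the error at level $m$ is at most

$$2m^{1/4}\big(2^{m(H-1)}+m^{-1/2}B_m(n)\big).$$

These errors are negligible in total. Thus, up to $o(1)$ in $L^2$, the variable $n^{-H}\sum\beta_iS(nt_i)$ is the sum over $j$ of the series (2.11) of type $j$, with each term multiplied by $\omega_j(m)^{1/\alpha}$.

We replace this factor by $\omega_j(\log_2n)^{1/\alpha}$, supplying independent copies for the missing values of $\ell$. The function $\omega_j$ has Lipschitz constant at most $1/M_{j-1}$, and $1/\alpha>\frac12$. By (2.10), the error for type $j$ has norm at most

$$C_\varphi C_jM_{j-1}^{-1/2}\sum_{m\in\mathbb Z}|m-\log_2n|^{1/2}2^{-\gamma|m-\log_2n|}\le C_\varphi'M_{j-1}^{-1/4}.$$

This bound is summable in $j$. For fixed $j$, the error tends to zero by (2.10), since $\omega_j$ has compact support. Hence

$$n^{-H}\sum_i\beta_iS(nt_i)=\sum_j\omega_j(\log_2n)^{1/\alpha}Z_{j,n}(\varphi)+o(1)$$

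in $L^2$. At most two terms on the right are nonzero. They are independent, their indices tend to infinity, and the values $\omega_j(\log_2n)$ sum to one. By (2.12) and stability, the right side converges in law to $Z(\varphi)$ for every rational $\varphi$.

This gives tightness and joint convergence at rational times. By stationarity and the convergence at $t=1$, the increment $n^{-H}(S(nt)-S(nt'))$ converges in law to $|t-t'|^HZ(1)$ for $t>t'$. The convergence therefore extends to all times. □

*Proof of Theorem 1.3.* In the three cases, respectively, let $N$ be the degree of $f$, an even integer $N\ge2$ with $f_N\ne0$, or an integer $N\ge1/\epsilon$. Write $S(n)=Q_n+R_n$, where $Q_n$ contains the chaoses of order at most $N$. Then $R_n=0$ in the first case, and in general

$$\|R_n\|^2\le\|f\|^2\sum_{i,i'\le n}|r(i-i')|^{N+1}.$$

In the third case this is $O(n)$. In the second case, for every $\delta>0$, it is at most $\delta\sum r(i-i')^N+C_\delta n$, while $\|Q_n\|^2\ge f_N^2N!\sum r(i-i')^N$. So in all cases,

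$$\|R_n\|=o(\|Q_n\|+a_n).$$

By hypercontractivity [10], $\|Q_n\|_{L^p}\le C_{p,N}\|Q_n\|$ for every $p<\infty$. Suppose that $\|Q_n\|/a_n\to\infty$ along a subsequence. Then $(Q_n-a_n')/\|Q_n\|\to0$ in probability along it. This is impossible, because $Q_n/\|Q_n\|$ has variance one and bounded fourth moment.

Hence $Q_n/a_n$ is bounded in every $L^p$, and $R_n/a_n\to0$ in $L^2$. Tightness forces $a_n'/a_n$ to be bounded. Fatou's lemma, applied to $(Q_n-a_n')/a_n$, completes the proof. □
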